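# Stable soap films cannot avoid a tetrahedral singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a stable integral 2-varifold in $\mathbb R^3$ with density at infinity less than 2 is a plane, a triple junction or the tetrahedral cone $T$. For $2\le n\le6$, we prove that a stable integral $n$-varifold in $\mathbb R^{n+1}$ close to $T\times\mathbb R^{n-2}$ is a $C^{1,\alpha}$ perturbation of that cone. No minimizing, orientability or "no-holes" hypothesis is needed.

## 1. Introduction

Let $p_1,\dots,p_4\in\mathbb R^3$ be the vertices of a regular tetrahedron with unit edges, centred at $0$. Let $T$ be the set where $\max_i x\cdot p_i$ is attained at least twice. It consists of six sectors of angle $\ell=\arccos(-1/3)$, with unit normals $p_i-p_j$. Its density is $\Theta=3\ell/\pi\approx1.82$. Let $Y\subset\mathbb R^3$ be the union of three half-planes meeting at $120^\circ$.

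Put $m=n-2$, write points of $\mathbb R^{n+1}$ as $(x,y)\in\mathbb R^3\times\mathbb R^m$, and set $\mathbf T=T\times\mathbb R^m$. Its *spine* is $\{x=0\}$.

We call an integral $n$-varifold $V$ in an open subset of $\mathbb R^{n+1}$, with weight $\mu$, **stable** if it is stationary and its second variation $Q(X)=\int q(DX,\nu)\,d\mu$ is nonnegative for every smooth, compactly supported ambient vector field $X$. Here $\nu$ is a unit normal, $(e_i)$ is an orthonormal tangent frame, and
$$q(A,\nu)=\sum_i\langle Ae_i,\nu\rangle^2+\Big(\sum_i\langle Ae_i,e_i\rangle\Big)^2-\sum_{i,j}\langle Ae_i,e_j\rangle\langle Ae_j,e_i\rangle .$$
The variations may move the singular set.

### The problem and previous results

Can a film be close to $\mathbf T$ and have no tetrahedral point? Topology allows it: Hardt's configuration replaces the vertex by two triple curves and two tunnels [LM, BPP]. This possibility is the obstacle to an $\varepsilon$-regularity theorem at $\mathbf T$, the basic case of Question 1.1 in [CES]. The best previous results are the following.

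* Colombo, Edelen and Spolaor [CES], extending Simon [S2], proved $\varepsilon$-regularity for stationary varifolds **assuming** that points of density at least $\Theta$ occur all along the spine. They verified this *no-holes condition* for varifolds carried by integral cycles.
* Caselli and Lihn [CL] proved in 2026 that a two-dimensional **Almgren minimizer** in $\mathbb R^3$ close to $T$ has a tetrahedral point. Hence entire minimizers are cones. This settled a problem of David [D], after partial results of Liang [L]. Their competitor moves the film a definite distance, so the proof does not apply to stable films. (A structure theorem for minimizing sets in higher dimensions has been announced by White; see [CES].)
* Wang [W] proved that complete stable Plateau surfaces in $\mathbb R^3$ with quadratic area growth are piecewise flat, provided they are **orientable**. This means that no complementary region lies on both sides of a sheet, which excludes tunnels like Hardt's from the outset.

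### New results

**Theorem 1.** A nonzero stable 2-varifold in $\mathbb R^3$ with density at infinity less than $2$ is a plane or is congruent to $Y$ or $T$, with multiplicity one.

Two parallel planes show that the constant 2 is sharp.

**Theorem 2.** Let $2\le n\le6$ and $\delta>0$. Every stable $n$-varifold $V$ in $B_1\subset\mathbb R^{n+1}$ that is sufficiently close to $\mathbf T$ in the varifold topology has the following properties.

(a) Within distance $\delta$ of each point of $\{0\}\times B^m_{1/2}$ there is a point at which a rotation of $\mathbf T$ is a tangent cone of $V$.

(b) In $B_{1/4}$, $V$ is a $C^{1,\alpha}$ perturbation of $\mathbf T$, with $\alpha=\alpha(n)>0$.

**Corollary 3.** Let $2\le n\le6$.

(i) A stable $n$-varifold in $\mathbb R^{n+1}$ with $\mathbf T$ as a tangent cone at infinity is a translate of $\mathbf T$.

(ii) Let $V$ be stable, with density less than 2 everywhere. Outside a relatively closed set of dimension at most $n-3$, its support is locally a $C^{1,\alpha}$ perturbation of a hyperplane, of $Y\times\mathbb R^m$ or of $\mathbf T$.

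Almgren minimizers are stable, so the case $n=2$ contains the results of [CL] quoted above. We do not settle the case $n\ge7$, or the case of stationary varifolds that are not stable. The essential use of $n\le6$ is in Lemma 4.

### Method

Bellettini, Paolini and Pasquarelli [BPP], following Brakke [B], thread an *invisible wire* through each tunnel and pose a variational problem on a cover of the complement. They do this to construct films. A similar wire appears in our argument, which destabilizes them.

We minimize Dirichlet energy on the infinite cyclic cover defined by a wire. We then turn the minimizer into variations by extending Ros's harmonic-form method [R] across triple curves. The existence of the tunnel is known [D, L], and its linking number is also used in [CL].

For $n>2$ we slice perpendicular to the long direction, as in the area comparison of [BPP]. We combine a new stability inequality with the paired calibration of [LM] and a blow-up argument in the style of [S2].

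## 2. Standard facts

**(F1)** We use the compactness, constancy and monotonicity theorems for stationary integral varifolds [A, S1], and Almgren's stratification. In particular, an entire stationary varifold whose density at some point equals its density at infinity is a cone about that point. Stability passes to varifold limits, since $q$ is continuous.

**(F2)** A stationary integral 2-cone in $\mathbb R^3$ with density in $(0,2)$ is a plane, $Y$ or $T$, up to rotation. Indeed, its link is a finite geodesic net [AA], necessarily with multiplicity one and only triple junctions. There are ten such nets [T], and the other seven have length greater than $4\pi$.

**(F3)** (Allard [A] and Simon [S2]; see also [CES]. Higher regularity is in [KNS, K].) Let $K$ be a hyperplane, or be congruent to $Y\times\mathbb R^m$ or $\mathbf T$. Let $U'\Subset U$ be open sets, with $U$ disjoint from the spine in the last case. A stationary integral varifold sufficiently close to $K$ in $U$ has multiplicity one in $U'$. There it is the image of $K$ under a continuous map $\mathrm{id}+u$ satisfying
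$$\|u\|_{C^{1,\alpha}}^2\le C\int_U\operatorname{dist}(\cdot,K)^2\,d\mu$$
on each closed face. The faces are smooth up to their edges and meet at $120^\circ$. Along sequences converging to $K$, they converge smoothly up to their edges.

If $\varepsilon_k\to0$ and $u_k/\varepsilon_k$ is bounded in $C^{1,\alpha}$, its normal parts subconverge in $C^1$ to a *Jacobi field* $v$. This means that $v$ is harmonic on each face and smooth up to the edges, and that at each edge
$$v_1+v_2+v_3=0,\qquad \partial_{n_1}v_1=\partial_{n_2}v_2=\partial_{n_3}v_3. \tag{1}$$
Here $n_j$ are the outer conormals, and the three unit normals are chosen with sum zero.

**(F4)** [CES] Suppose that a class of stationary integral varifolds is closed under rigid motions, dilations and restriction, and satisfies Theorem 2(a) for every $\delta$. Then it satisfies Theorem 2(b). This is their regularity theorem under the no-holes condition, obtained by iterating their Theorem 3.1.

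## 3. Proof of Theorem 1

By (F2), the density at infinity is $1$, $3/2$ or $\Theta$. In the first two cases, (F3) gives a point of that density, and (F1) finishes the proof. In the third case we are likewise done if some point has density $\Theta$. Assume that none does.

Then $M=\operatorname{spt}\mu$ consists of smooth minimal sheets meeting in threes along smooth curves. Every tangent cone at infinity is a rotation of $T$. Hence, as $r\to\infty$, $M/r$ becomes smoothly close on fixed annuli to rotations of $T$.

Outside a large ball $B_{R_0}$, the complement of $M$ therefore has four chambers $U_1,\dots,U_4$. The triple curves have four ends, and each end is adjacent to a different triple of chambers. The set $M$ is connected, because its exterior part is connected and it has no compact component.

### Step 1. The invisible wire

Some triple curve joins two of the four ends. Label the chambers so that $U_1$ is adjacent to its first end but not to its second. Push a long compact arc of this curve off $M$, into the adjacent sector that starts in $U_1$. The resulting path avoids $M$ and ends in a different chamber.

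Continue the path to infinity through the middle of both chambers. We obtain a proper, piecewise smooth curve $\gamma:\mathbb R\to\mathbb R^3\setminus M$. Its length in $B_r$ is at most $Cr$ for $r\ge1$, and
$$|x-\gamma(t)|\ge c\,(1+|x|+|\gamma(t)|)\qquad(x\in M).$$
The Biot–Savart form
$$\eta_x=\frac1{4\pi}\Big\langle\int\frac{\gamma'(t)\times(x-\gamma(t))}{|x-\gamma(t)|^3}\,dt,\ dx\Big\rangle$$
is closed off $\gamma$, and $|\eta|\le C/(1+|x|)$ on $M$. For large $r$, its period on the loop $\Gamma_r=\partial(U_1\cap\partial B_r)\subset M$ is $\pm1$. A primitive of $\eta$ is a height function on the infinite cyclic cover defined by the wire.

### Step 2. The height function of least energy

Let $f_R$ minimize $\int_{M\cap B_R}|\eta+df|^2$ among functions that are $H^1$ on the sheets and have matching traces on the triple curves. Put $G(r)=\int_{M\cap B_r}|df_R|^2$. Comparison with $f=0$ gives $G(R)\le C\log R$.

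Let $R_0\le r\le R/2$, and let $\chi$ be a cutoff equal to 1 on $B_r$ and supported in $B_{2r}$. Test the Euler–Lagrange equation with $\chi^2(f_R-\bar f)$, where $\bar f$ is the mean on $M\cap(B_{2r}\setminus B_r)$. These annuli satisfy a uniform scaled Poincaré inequality, so
$$G(r)\le C\big(G(2r)-G(r)\big)+C\log r .$$
Thus $G(r)\le\frac C{C+1}G(2r)+\log r$. Iteration gives $G(r)\le C\log r$, uniformly in $R$.

Subtract constants and take a weak $H^1_{\rm loc}$ limit $f$. The form $\omega=\eta+df$ is closed and satisfies
$$\int_M\langle\omega,d\varphi\rangle=0\quad(\varphi\in H^1_c(M)),\qquad\int_{M\cap B_r}|\omega|^2\le C\log r. \tag{2}$$

On a triple curve, let $\tau$ be a unit tangent and put $\nu_j=\tau\times n_j$. Then $\sum n_j=\sum\nu_j=0$. Local primitives of $\omega$ are harmonic on the three sheets and agree on the curve, and their conormal derivatives sum to zero. This is an elliptic boundary problem: Dirichlet for the differences and Neumann for the sum. Hence $\omega$ is smooth up to the edges, with scale-invariant estimates on large annuli.

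Let $A(r)=r\max_{M\cap\partial B_r}|\omega|$. The period on $\Gamma_r$ and (2) give, for large $r$,
$$c\le A(r)\le C\sqrt{\log r}. \tag{3}$$

### Step 3. Stability imposes an extra edge condition

On each triple curve define
$$W=\omega(\tau)\tau+\tfrac23\sum_j\omega_j(n_j)n_j,$$
where $\omega_j$ is the restriction of $\omega$ to sheet $j$. Since $\sum_j\omega_j(n_j)=0$, we have $\langle W,n_j\rangle=\omega_j(n_j)$. By extending the normal components smoothly into the sheets, we extend $W$ to a continuous field on $M$, smooth on each closed sheet, with $\omega=\langle W,dx\rangle$.

Stability holds for compactly supported fields $Z$ of this regularity. To see this, let $\pi$ be the nearest-point projection to the triple curves, and interpolate between $Z\circ\pi$ and $Z$ in a thin tube about them. The result extends to a smooth ambient field. Its derivative on $M$ stays bounded as the tube shrinks, so it converges to $Z$ in $H^1(M)$.

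For any field $Z$, put $Z_{ij}=\langle D_{e_i}Z,e_j\rangle$. Summing over an orthonormal basis of constant vectors $a$, we have
$$\sum_a q(D(Z\times a),\nu)=(Z_{11}+Z_{22})^2+(Z_{12}-Z_{21})^2 . \tag{4}$$
Indeed, the sum does not depend on the basis. At a given point take $a=e_1,e_2,\nu$. The three terms are then $Z_{12}^2+Z_{22}^2$, $Z_{11}^2+Z_{21}^2$ and $2(Z_{11}Z_{22}-Z_{12}Z_{21})$.

The sheets are minimal and $\omega$ is harmonic, so $W_{11}+W_{22}=0$ and $W_{12}=W_{21}$. With a cutoff $\chi_R$ at scale $R$, (4) and (2) give
$$\sum_aQ(\chi_RW\times a)=\int|\nabla\chi_R|^2|\omega|^2\le CR^{-2}\log R\longrightarrow0 .$$
Since $Q\ge0$, the Cauchy–Schwarz inequality shows that $Z=W\times a$ satisfies $Q(Z,X)=0$ for every compactly supported $X$.

Integrate this identity by parts on the sheets. Fields $X$ supported away from the edges show that the interior term vanishes. The edge term from sheet $j$ is the inner product of $X$ with
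$$\langle D_{n_j}Z,\nu_j\rangle\nu_j+\langle D_\tau Z,\tau\rangle n_j-\langle D_\tau Z,n_j\rangle\tau .$$
The last two terms sum to zero over $j$. Hence
$$\langle D_{n_j}Z,\nu_j\rangle=\langle a,\nu_j\times D_{n_j}W\rangle$$
is independent of $j$, for every $a$.

So the three vectors $\nu_j\times D_{n_j}W$ coincide. Their common value is orthogonal to every $\nu_j$, and hence parallel to $\tau$. This means that $\langle D_{n_j}W,\tau\rangle=0$. Since $W_{12}=W_{21}$, we conclude that
$$\langle D_\tau W,n_j\rangle=0\qquad(j=1,2,3). \tag{5}$$

### Step 4. Contradiction at infinity

Let $w(t)=\max(t,1/t)^{1/2}$. By (3), the function $A(r)/w(r/k)$ attains its maximum over $r\ge R_0$ at some $r_k$, and $r_k\to\infty$. Since $w$ is submultiplicative, $A(r)\le A(r_k)w(r/r_k)$.

Pull $\omega/A(r_k)$ back to $M/r_k$. A subsequence converges smoothly on the closed sheets, away from $0$, to a harmonic form $\omega_\infty$ on a rotation of $T$. It satisfies
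$$\max_{|x|=1}|\omega_\infty|=1,\qquad|\omega_\infty|\le w(|x|)/|x| .$$

By (5), $\omega_\infty(n_j)$ is constant along each ray. It tends to zero at infinity, so it vanishes. On each sector, a primitive of $\omega_\infty$ therefore has zero Neumann data.

Expand this primitive in a cosine series. The radial factors $r^{\pm i\pi/\ell}$, $i\ge1$, violate the bound at $0$ or at infinity. Hence $\omega_\infty=c\,dr/r$. The constant $c$ is the same on all sectors, because tangential components agree on the rays.

Finally, apply (2) to rescalings of a radial cutoff equal to 1 near $0$. In the limit this gives $6\ell c=0$. So $\omega_\infty=0$, a contradiction. ∎

## 4. Stretching the spine

From now on $0\le m\le4$, and constants depend only on $n$ unless indicated. Write $\nu=(\nu_x,\nu_y)$ and put
$$s=|\nu_y|^2,\qquad b=x\cdot\nu_x,\qquad d=\operatorname{dist}(x,T),\qquad P_r=\{|x|<r,\ |y|<r\},$$
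$$\mathcal E_V(r)=r^{-n-2}\int_{P_r}(d^2+b^2+r^2s)\,d\mu .$$

The next estimate comes from a wave that stretches the spine and dilates the cross-sections at the same time.

**Lemma 4.** If $V$ is stable in $P_8$, then for every $\kappa>0$,
$$\int_{P_4}s^2\le\kappa\int_{P_8}s+C_\kappa\int_{P_8}(b^2+|x|^2s).$$

*Proof.* We may assume $m\ge1$. With $a=\nu\cdot A\nu$, the definition of $q$ gives
$$q(A,\nu)=(\operatorname{tr}A)^2-\operatorname{tr}A^2+|A^{\mathsf T}\nu|^2+2\nu\cdot A^2\nu-2a\operatorname{tr}A-a^2. \tag{6}$$

Let $X=(fx,g)$ have compact support in $P_8$, where $f\in\mathbb R$ and $g\in\mathbb R^m$ are smooth functions of $(|x|^2,y)$. Put
$$\tilde X=(2f+x\cdot\nabla_xf+\operatorname{div}_yg)X-D_XX,\qquad J=q(DX,\nu)-\operatorname{div}_{\nu^\perp}\tilde X .$$
Stationarity and stability give $\int J\,d\mu\ge0$.

Both $DX$ and $D\tilde X$ are combinations of the identity and of tensors $u\otimes u'$, where $u,u'$ range over $x$ and a basis of $\mathbb R^m$. The coefficients are smooth in $(|x|^2,y)$. By (6), $J$ is an even polynomial in $(b,\nu_y)$ with coefficients of the same kind.

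Its constant term vanishes. Indeed, if $b=0$ and $\nu_y=0$, the point lies in the hyperplane $\nu^\perp$, which contains the spine. The field $X$ is tangent to this hyperplane. On it we have $\tilde X=(\operatorname{div}X)X-D_XX$, so
$$\operatorname{div}\tilde X=(\operatorname{div}X)^2-\operatorname{tr}\big((DX)^2\big)=q.$$
It follows that
$$J=J|_{x=0,\,b=0}+O\big(|x|^2s+|b|\sqrt s+b^2\big), \tag{7}$$
with a constant depending on $X$.

Fix a smooth cutoff $\zeta(|x|^2,y)$, equal to 1 on $P_4$ and supported in $P_8$. For a unit vector $e\in\mathbb R^m$ and $\lambda\ge1$, take
$$f=\tfrac14\zeta\cos\vartheta,\qquad g=\lambda^{-1}\zeta\sin\vartheta\;e,\qquad\vartheta=\lambda\,e\cdot y+\vartheta_0,\qquad\vartheta_0\in\{0,\tfrac\pi2\}.$$
Write $\tilde X=(\tilde fx,\tilde g)$. At $x=0$ we have
$$\tilde f=(f+\operatorname{div}_yg)f-g\cdot\nabla_yf=\zeta^2\big(\tfrac5{16}\cos^2\vartheta+\tfrac14\sin^2\vartheta\big),\qquad\tilde g=2fg .$$
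When we sum over the two phases, $\tilde g$ cancels, and $\operatorname{div}_{\nu^\perp}\tilde X$ sums to $\frac9{16}\zeta^2(2+s)$.

Also at $x=0$, we have $DX=\zeta\cos\vartheta\,A_e+O(1/\lambda)$. Here $A_e=\frac14\Pi+e\otimes e$, and $\Pi$ is the projection onto $\mathbb R^3$. With $t=(e\cdot\nu_y)^2$, formula (6) gives
$$q(A_e,\nu)=\tfrac98-t+\tfrac{13}{16}s-(t-s/4)^2 .$$
Therefore
$$\sum_{\vartheta_0}J|_{x=0,\,b=0}=\zeta^2\big[\,s/4-t-(t-s/4)^2\big]+O(s/\lambda).$$
The error contains a factor $s$ because it is an even polynomial in $\nu_y$ with no constant term.

Now average over $e$. The mean of $t$ is $s/m$, which is at least $s/4$ **because $m\le4$**. The mean of $(t-s/4)^2$ is $c_ms^2$ with $c_m>0$. Choose $\lambda$ large, integrate (7), and apply Young's inequality to $|b|\sqrt s$. ∎

## 5. Slicing

Say that two measures are *$\delta$-close in a ball* if their integrals differ by at most $\delta$ on every 1-Lipschitz function supported in that ball.

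**Lemma 5.** For every $\delta>0$ there are $\Lambda>12$ and $\varepsilon_1>0$ with the following property. Let $V$ be stable in $B_\Lambda$, with density ratio at most $1.9$ in every ball contained in $B_\Lambda$. If $\int_{B_\Lambda}s^2\le\varepsilon_1$, then $V$ is $\delta$-close in $B_{12}$ to $K\times\mathbb R^m$, where $K$ is empty, a plane, or congruent to $Y$ or $T$.

*Proof.* Otherwise take a limit of counterexamples with $\Lambda\to\infty$ and $\varepsilon_1\to0$. The limit is entire and stable, and has $s=0$. Stationarity makes it invariant in $y$, so it equals $V_0\times\mathbb R^m$.

Testing with $\varphi(y/R)X(x)$ and letting $R\to\infty$ shows that $V_0$ is stable. Its density at infinity is at most $1.9$. Theorem 1 now gives a contradiction. ∎

For $V$ close to $\mathbf T$, put
$$E^2=\int_{P_4\cap\{|x|>1/2\}}d^2,\qquad F=E^2+\int_{P_4}\big(s^2+|b|\sqrt s\big).$$
Note that $F\le C\mathcal E_V(8)$. On the sheet separating chambers $i$ and $j$, orient $\nu$ into chamber $i$ and put $N=p_i-p_j$.

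**Lemma 6.** There are $C,\sigma_0>0$ with the following property. If $\sigma=2^{-j_0}\le\sigma_0$, and $V$ is stable in $P_8$ and sufficiently close to $\mathbf T$ (depending on $\sigma$), then
$$\int_{P_1}s+\int_{P_1\cap\{|x|>\sigma\}}|\nu-N|^2\le CF, \tag{8}$$
$$\int_{P_1\cap\{|x|<\sigma\}}b^2\le C\sigma F. \tag{9}$$

*Proof.* **Step 1. Stopping cubes.** Fix a small $\delta=\delta(n)$, take $\Lambda$ and $\varepsilon_1$ from Lemma 5, and let $\sigma_0\le1/(4\Lambda)$. Since $\Theta<1.9$, closeness and monotonicity bound the density ratios by $1.9$ in all balls of radius at most 1 centred in $P_3$.

Consider the dyadic cubes in $\mathbb R^m$ of side $\sigma$ that meet $B_2^m$, together with their descendants. (If $m=0$ there is one cube at each scale.) A cube $I$, with centre $y_I$ and side $r_I$, is *bad* if
$$\int_{\{|x|<1\}\times B(y_I,\Lambda r_I)}s^2>\varepsilon_1r_I^n .$$
For $V$ close enough to $\mathbf T$, no cube of side $\sigma$ is bad. A cube is *good* if it lies in no bad cube. The family $\mathcal B$ of maximal bad cubes satisfies
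$$\sum_{I\in\mathcal B}r_I^n\le CF. \tag{10}$$

To prove (10), choose a disjoint subfamily of the balls $B(y_I,\Lambda r_I)$ greedily, in order of decreasing size. Each $I\in\mathcal B$ lies in the triple of a chosen ball belonging to some $I'$ with $r_{I'}\ge r_I$. The cubes assigned to $I'$ are disjoint, so they contribute $\sum r_I^2|I|\le Cr_{I'}^n$. Summing over $I'$ and using badness gives (10).

**Step 2. Structure of the slices.** To each good cube $I$ we assign a copy $T_I$ of $T$, with vertex $\xi_I$. We require that, after rescaling by $1/r_I$ about $(\xi_I,y_I)$, $V$ is $\delta$-close to $T_I\times\mathbb R^m$ in $B_{10}$.

If $r_I=\sigma$, take $T_I=T$. If $I$ has parent $\hat I$, apply Lemma 5 at $(\xi_{\hat I},y_I)$ and scale $r_I$. At this scale, the distance between the resulting set $K$ and $T_{\hat I}$ tends to zero with $\delta$. For small $\delta$, $K$ is therefore a copy of $T$ with vertex within $r_I/100$ of $\xi_{\hat I}$. Take $T_I=K$. Errors do not accumulate, because Lemma 5 restores the same $\delta$ at every step.

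Fix $y\in B_2^m$. For $-1\le j\le j_0$, let $B^j=B(0,2^{-j})\subset\mathbb R^3$. For $j>j_0$, let $B^j=B(\xi_I,2^{-j})$, as long as the cube $I\ni y$ of side $2^{-j}$ is good. These balls are nested.

Call the last ball the *hole* of the slice, and let $\rho(y)$ be its radius. If there is no last ball, the hole is a point and $\rho(y)=0$. Let $H$ be the union of the holes. The point holes form a $\mu$-null set, since for each small $r$ they are covered by $Cr^{-m}$ balls of radius $r$. So (10) gives
$$\mu(H)+\int\rho^2\,dy\le CF. \tag{11}$$

By (F3), near each shell $B^j\setminus B^{j+1}$, and near each union of two consecutive shells, the slice is a $C^1$-small perturbation of a tetrahedral cone. Moreover $|\nu_x|\ge1/2$ there.

Carry the chamber labels inward from $|x|=2$. Outside its hole, the slice then divides $B^{-1}$ into four chambers $U_i(y)$, separated by six sheets. Let $G_y$ be the union of these sheets, and let $G$ be the union of the sets $G_y\times\{y\}$. The labels define $\nu$ and $N$ on $G$.

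**Step 3. Calibration.** Let $\chi(|x|)$ be smooth and nonincreasing, equal to 1 for $|x|\le1$ and supported in $|x|<2$. Put $w=2\chi+|x|\chi'$. Then $w=2$ for $|x|\le1$, and $\int_Tw=0$.

Apply the divergence theorem to $wp_i$ on $U_i(y)$ and sum over $i$:
$$\sum_i\int_{U_i(y)}\nabla w\cdot p_i=-\int_{G_y}w\,\frac{N\cdot\nu}{|\nu_x|}\,d\mathcal H^2+O(\rho(y)^2).$$
For the chambers of $T$ itself, the left side equals $-\int_Tw=0$.

The field $\nabla w$ is radial and supported in $1\le|x|\le2$, where the slice is $CE$-close to $T$ in $C^1$. In that shell, the labels of the two partitions differ on a set of volume $O(E)$. At a point with labels $i$ and $j$ we have $x\cdot(p_i-p_j)=O(E)$. Hence the left side is $O(E^2)$.

Let $\varphi(y)$ be a cutoff equal to 1 on $B_1^m$ and supported in $B_2^m$. The Jacobian of the projection to $y$ is $|\nu_x|$. The coarea formula and (11) give
$$\Big|\int_G\varphi w\,N\cdot\nu\,d\mu\Big|\le CF. \tag{12}$$

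On the other hand, stationarity for the field $\varphi\chi\,(x,0)$ reads
$$\int\varphi\big(w+\chi s-\chi'b^2/|x|\big)=\int\chi\,b\,\nabla\varphi\cdot\nu_y\le CF .$$
Subtract (12), and use $\chi'\le0$ and (11). This gives
$$\int_G\varphi w(1-N\cdot\nu)+\int\varphi\chi s\le CF .$$
The quantity $w(1-N\cdot\nu)$ equals $|\nu-N|^2$ for $|x|\le1$, and is $O(E^2)$ for $|x|\ge1$. Thus
$$\int_{G\cap P_1}|\nu-N|^2+\int_{P_1}s\le CF, \tag{13}$$
which proves (8).

**Step 4. Heights.** Put
$$a(y)=E^2+\int_{G_y\cap\{|x|<1\}}|\nu-N|^2\,d\mathcal H^2 .$$
By (13), $\int_{B_1^m}a\,dy\le CF$.

On a sheet of $G_y$, the function $h=x\cdot N$ has tangential gradient at most $|\nu-N|$. It is $O(E)$ on the outermost shell. By the two-dimensional Poincaré inequality, its means on consecutive shells differ by at most $C\sqrt{a(y)}$. A second use of that inequality gives
$$\int_{G_y\cap(B^j\setminus B^{j+1})}h^2\le C\,4^{-j}(j+2)^2a(y).$$

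The sum over $j\ge j_0$ is at most $C\sigma a(y)$. In the region $|x|<\sigma$, we have $|b|\le|h|+\sigma|\nu-N|$ on $G$ and $|b|\le\sigma$ on $H$. Integrating in $y$ and using (11) and (13) proves (9). ∎

**Lemma 7.** If $V$ is stable in $P_8$ and sufficiently close to $\mathbf T$, then
$$\mathcal E_V(1)\le\tfrac1{16}\mathcal E_V(8)+C\int_{P_8}(b^2+|x|^2s)+C\int_{P_8\cap\{|x|>1/2\}}d^2 .$$

*Proof.* Let $\beta(x)=\big(\sum_S\operatorname{dist}(x,S)^{-2}\big)^{-1}$, where $S$ ranges over the six sectors of $T$, and let $\beta=0$ on $T$. This function is $C^1$, homogeneous of degree two and comparable to $d^2$. It satisfies $|\nabla\beta|\le Cd$.

With $\varphi$ and $\chi$ as above, stationarity for $\varphi\chi\beta\,(x,0)$ gives
$$\int\varphi\chi(4+s)\beta\le C\int\varphi\chi\,d\,|b|+CE^2+C\int_{P_2}|b|\sqrt s .$$
Hence $\int_{P_1}d^2\le CF+C\int_{P_2}b^2$. Adding (8), with $\sigma$ fixed, we get
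$$\mathcal E_V(1)\le CF+C\int_{P_2}b^2.$$
Now estimate $F$ by Young's inequality and Lemma 4, with $\kappa$ small. ∎

## 6. Excess decay

**Lemma 8.** Let $v$ be a Jacobi field on $\mathbf T\cap P_1$ away from the spine, with $\int(v^2+|\nabla v|^2)\le1$. There is a Killing field $Z$, with $\|Z\|_{C^1(P_1)}\le C$, such that $v'=v-Z\cdot N$ satisfies
$$\int_{\mathbf T\cap P_R}\big(v'^2+R^2|\nabla v'|^2\big)\le CR^{n+3}\qquad(R\le1/8).$$

*Proof.* On the link $\Gamma=T\cap S^2$, consider the self-adjoint problem $-\phi''=\gamma^2\phi$ with vertex conditions (1).

For $\gamma=0$, the solutions are constant on the edges and form the cycle space of the complete graph $K_4$. This space has dimension 3, so it consists of the normal parts of translations.

Let $0<\gamma<\pi/\ell$. Orient each edge using its normal and the orientation of $S^2$. Then $\psi=\phi'$ is a continuous scalar eigenfunction whose outgoing derivatives sum to zero at each vertex. It is determined by its vertex values, and these satisfy
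$$\sum_{z'\ne z}\psi(z')=3\cos(\gamma\ell)\,\psi(z).$$
The adjacency eigenvalues of $K_4$ are $3,-1,-1,-1$. Hence $\gamma=1$, and the eigenspace consists of the normal parts of rotations. All remaining eigenvalues have $\gamma\ge\pi/\ell>3/2$.

Put $r=|x|$, and regard functions of $(r,y)$ as functions on $\mathbb R^2\times\mathbb R^m$ that are radial in the first factor. The function $\|v(r,\cdot,y)\|_{L^2(\Gamma)}$ lies in $H^1$ and is subharmonic off $\{r=0\}$. That set has zero capacity. So the function is subharmonic everywhere, and is bounded by $C$ for $r,|y|\le1/2$.

Now split $v$ into three spectral parts, and work in the region $r,|y|\le1/4$.

* Each coefficient with $\gamma=0$ is bounded, harmonic and radial. It therefore equals $c+c'\cdot y+O(r^2+|y|^2)$.
* Each coefficient with $\gamma=1$, multiplied by the cosine of the polar angle in $\mathbb R^2$, is bounded and harmonic. The coefficient therefore equals $cr+O(r^2+|y|^2)$.
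* The $L^2(\Gamma)$ norm $g$ of the remainder satisfies $\Delta g\ge\frac94g/r^2$ weakly for $r>0$. Equivalently, $g/r^{3/2}$ is subharmonic as a radial function on $(\mathbb R^5\setminus0)\times\mathbb R^m$. It is $O(r^{-3/2})=o(r^{-3})$, so its singularity is removable. The mean value inequality gives $g\le Cr^{3/2}$.

The leading terms form the normal part of a Killing field
$$Z=(a+By+Sx,\,-B^{\mathsf T}x),$$
with $S$ skew. Thus $\|v'(r,\cdot,y)\|_{L^2(\Gamma)}\le C(r+|y|)^{3/2}$, which gives the estimate for $v'$.

The gradient estimate follows from Caccioppoli's inequality. The edge terms cancel by (1), and a logarithmic cutoff removes the spine. ∎

**Proposition 9.** There are $\theta\in(0,1/8)$ and $C_0$ with the following property. Let $V$ be stable in $P_8$ and sufficiently close to $\mathbf T$, with $\varepsilon^2=\mathcal E_V(8)$ sufficiently small. Then there is a rigid motion $g$, with $|g-\mathrm{id}|\le C_0\varepsilon$ on $P_8$, such that
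$$\mathcal E_{gV}(8\theta)\le\varepsilon^2/4 .$$

*Proof.* If $\varepsilon=0$, take $g=\mathrm{id}$. Otherwise consider any sequence of stable $V_k\to\mathbf T$ with $0<\varepsilon_k\to0$. It suffices to prove the conclusion along a subsequence, with $\theta$ and $C_0$ depending only on $n$.

By (F3), the normal displacements divided by $\varepsilon_k$ subconverge in $C^1$, away from the spine, to a Jacobi field $v$. The constant in (8) is independent of $\sigma$, so
$$\int_{\mathbf T\cap P_1}(v^2+|\nabla v|^2)\le C.$$
Take $Z$ and $v'$ from Lemma 8, and put $V_k'=\exp(-\varepsilon_kZ)V_k$. The normalized displacements of $V_k'$ converge to $v'$. Set
$$e(R)=\limsup_k\varepsilon_k^{-2}\mathcal E_{V_k'}(R).$$
The rigid motion changes $d$, $b$ and $\sqrt s$ by $O(\varepsilon_k)$, so $e(1/8)\le C$.

Fix $R\le1/64$, and apply Lemma 7 to $V_k'$ at scale $R$. For large $k$, the tube $\{|x|<\sigma/2\}$ contributes at most $C\sigma\varepsilon_k^2$ to $\int_{P_{8R}}(b^2+|x|^2s)$. This follows from (9) for $V_k$ and from the bound $C\sigma^2$ on the mass of the tube.

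Away from that tube, $d/\varepsilon_k$, $b/\varepsilon_k$ and $\sqrt s/\varepsilon_k$ converge in $L^2$ to $|v'|$, $v'-r\partial_rv'$ and $|\nabla_yv'|$ respectively. Let $k\to\infty$ and then $\sigma\to0$. Lemma 8 gives
$$e(R)\le\tfrac1{16}e(8R)+CR^{-n-2}\int_{\mathbf T\cap P_{8R}}\big(v'^2+R^2|\nabla v'|^2\big)\le\tfrac1{16}e(8R)+CR .$$
By iteration, $e(8^{-j})\le C8^{-j}$ for $j\ge1$. Choose $\theta$ to be a negative power of 8 so small that $e(8\theta)\le1/8$. ∎

### Proof of Theorem 2

For (a), it suffices to treat finitely many points of the spine. After translating and dilating, consider stable $V_k\to\mathbf T$ in $P_9$. Then $\varepsilon_k^2=\mathcal E_{V_k}(8)\to0$. We must find tetrahedral points of $V_k$ tending to $0$.

Apply Proposition 9 repeatedly, replacing $V$ by $\theta^{-1}gV$ at each step. The $j$-th iterate $V_k^j$ has excess at most $4^{-j}\varepsilon_k^2$.

For large $k$, the iteration never leaves a fixed small neighbourhood $\mathcal U$ of $\mathbf T$. Suppose it did. The last iterates before the first exit would subconverge in $P_2$ to a stationary integral varifold supported in $\mathbf T$. By the constancy theorem, this limit has constant integer multiplicity on each face. If $\mathcal U$ is small, it therefore equals $\mathbf T$. The next iterates would then converge to $\mathbf T$ in $P_8$, a contradiction.

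Fix a large $k$, and write $V_k^j=\theta^{-j}O_j(V_k-z_j)$ with rotations $O_j$. Then
$$|O_{j+1}-O_j|\le C2^{-j}\varepsilon_k,\qquad|z_{j+1}-z_j|\le C\theta^j2^{-j}\varepsilon_k .$$
So $O_j\to O$ and $z_j\to z$, with $|z|\le C\varepsilon_k$ and $|z-z_j|=o(\theta^j)$. The same constancy argument shows that $V_k^j\to\mathbf T$ as $j\to\infty$. Hence $O^{-1}\mathbf T$ is a tangent cone of $V_k$ at $z$.

This proves (a). Part (b) follows from (F4). ∎

### Proof of Corollary 3

(i) Apply Theorem 2(a) to the blow-down sequence. It gives a point $z$ of density $\Theta$, which equals the density at infinity. By (F1), $V$ is a cone about $z$, so $V=z+\mathbf T$.

(ii) By stratification, every point outside a set of dimension at most $n-3$ has a tangent cone congruent to $K\times\mathbb R^{n-2}$. By (F2), $K$ is a plane, $Y$ or $T$. Then (F3) or Theorem 2(b) describes $V$ near that point. The set of points with such a description is relatively open. ∎
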